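\documentclass[11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{metatheorem}[theorem]{``Theorem''}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

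\title[Freezing for Maxwell--Klein--Gordon]
{Freezing of the electromagnetic field for the two-dimensional
Maxwell--Klein--Gordon system at Gibbs equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Maxwell--Klein--Gordon (abelian Higgs) system on the two-dimensional torus at Gibbs equilibrium, through its gauge-invariant lattice approximation. We treat both the Hamiltonian flow with the Gauss law and the damped equation forced by space-time white noise. The problem is subcritical and its parabolic counterpart is well-posed. We prove that the hyperbolic dynamics nevertheless has no continuum limit, for any polynomial renormalization of the potential of polylogarithmic size.
(i)~As the mesh $\eps$ tends to $0$, the magnetic field becomes constant in time, at the rate $|\log\eps|^{-1/2}$. This rate is optimal for the quartic Higgs potential.
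(ii)~The transverse electric field is a white noise at each time, but its time averages vanish. In particular, no subsequence converges in law as a continuous function of time with values in distributions.

The cause is a logarithmic divergence of the variance of the current, of the type found by Oh and Okamoto for the quadratic stochastic wave equation. We show that this variance appears as the coefficient of the electric field in a balance law for the nonlinear dynamics. Thus, at equilibrium, the potential obstruction found by Bringmann and Rodnianski does rule out well-posedness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gauge theories with singular randomness}

We consider the Maxwell--Klein--Gordon system (MKG) on $\T^2=(\R/2\pi\Z)^2$, written in the temporal gauge:
\begin{equation}\label{MKG}
\begin{cases}
\partial_t^2A+\gamma\partial_tA+\curl^*\curl A=\im(\bar\phi D_A\phi)+\sqrt{2\gamma}\,\xi,\\
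\partial_t^2\phi+\gamma\partial_t\phi+D_A^*D_A\phi+2V'(|\phi|^2)\phi=\sqrt{2\gamma}\,\zeta.
\end{cases}
\end{equation}
Here $A$ is a real vector field, $\phi$ is complex-valued, $D_A=\nabla-iA$, $\gamma\ge0$, and $\xi,\zeta$ are independent space-time white noises. The electric and magnetic fields are $E=\partial_tA$ and $B=\curl A$. Formally, \eqref{MKG} preserves the product of the abelian Higgs measure for $(A,\phi)$ and white noise for the velocities. When $\gamma=0$, one may also impose the Gauss law. This gives the classical MKG system, which has its own formally invariant Gibbs measure.

The static and parabolic theories of this model are well developed. The measure was constructed in two dimensions from lattice approximations by Brydges, Fr\"ohlich, and Seiler \cite{BFS}; see also King \cite{King}. Shen \cite{Shen} proved short-time convergence of the lattice Langevin dynamics, and Bringmann and Cao \cite{BC} proved global well-posedness of the parabolic stochastic abelian Higgs equations. See \cite{CCHS} for the non-abelian case. For scalar fields, much of the parabolic theory now has a hyperbolic counterpart. Invariant Gibbs dynamics are known for the cubic wave equation on $\T^2$, with or without damping and noise \cite{OTh,GKOT}, and on $\T^3$ \cite{BDNY}. The Gibbs data for \eqref{MKG} lie just below $L^2$, which is subcritical for the probabilistic scaling of \cite{DNY}. One might therefore expect the same picture for gauge theories.

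Bringmann and Rodnianski \cite{BR} took up this problem. They proved global well-posedness for a model on $\T^2$ in which $A$ is driven by space-time white noise and acts on $\phi$, but does not feel the current of $\phi$. For the coupled stochastic MKG system, they showed that a probabilistic null form estimate fails, and identified this as a potential obstruction to well-posedness. The failure of an estimate for free waves does not determine the behavior of the nonlinear solutions, and the following question remained:
\emph{does the two-dimensional MKG system have a renormalized dynamics at Gibbs equilibrium?}
We answer it in the negative for the standard gauge-invariant regularization.

\begin{metatheorem}
Approximate \eqref{MKG} on a lattice, renormalize the potential, and start from the Gibbs measure, with or without the Gauss law. In the continuum limit the magnetic field does not move, and the electric field does not converge as a function of time.
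\end{metatheorem}

Theorem \ref{THM} and Proposition \ref{PROP:sharp} give the precise statements.

\subsection{The lattice dynamics}

Let $N$ be a large odd integer, $\eps=2\pi/N$, and $\Lambda_N=(\eps\Z/2\pi\Z)^2$. We write
\[
\int f=N^{-2}\sum_{x\in\Lambda_N}f(x),\qquad (f,g)=\re\int f\cdot\bar g,\qquad \|f\|^2=(f,f).
\]
Functions on $\Lambda_N$ are identified with trigonometric polynomials with frequencies $|p_j|<N/2$. Let $\nabla_j$ and $\nabla_j^-$ be the forward and backward difference quotients, and set
\begin{gather*}
\dv A=\nabla_1^-A_1+\nabla_2^-A_2,\qquad \curl A=\nabla_1A_2-\nabla_2A_1,\\
D_j\phi(x)=\frac{e^{-i\eps A_j(x)}\phi(x+\eps\mathbf e_j)-\phi(x)}\eps,\qquad H_A=D_1^*D_1+D_2^*D_2 .
\end{gather*}
The energy is
\[
\HH=\tfrac12\big(\|E\|^2+\|v\|^2+\|\curl A\|^2+(\phi,H_A\phi)\big)+\int V_N(|\phi|^2).
\]
We assume that, for some fixed $K_0$, the real polynomial $V_N$ has degree at most $K_0$, has coefficients bounded by $(\log N)^{K_0}$, and satisfies
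\begin{equation}\label{V}
V_N(r)\ge(\log N)^{-K_0}r-(\log N)^{K_0},\qquad r\ge0.
\end{equation}
This covers a positive mass term. It also covers every Wick-ordered defocusing polynomial of degree at least two in $r$, together with any mass counterterm of size $O(\log N)$.

With the current $J_j=\im(\bar\phi D_j\phi)$, the lattice version of \eqref{MKG} is
\begin{equation}\label{LMKG}
\begin{aligned}
dA&=E\,dt,& dE&=(-\curl^*\curl A+J-\gamma E)\,dt+\sqrt{2\gamma}\,d\beta,\\
d\phi&=v\,dt,& dv&=(-H_A\phi-2V_N'(|\phi|^2)\phi-\gamma v)\,dt+\sqrt{2\gamma}\,d\beta',
\end{aligned}
\end{equation}
where $\beta,\beta'$ are independent standard Brownian motions for $(\cdot,\cdot)$. We regard $A$ modulo the discrete group
\[
\mathcal Z_N=\{\alpha:\ \curl\alpha=0,\ \eps\alpha_j(x)\in2\pi\Z\text{ for all }j,x\},
\]
which leaves \eqref{LMKG} unchanged. Then $\HH$ is proper and $e^{-\HH}$ is integrable. Let $\rho=\im(\bar\phi v)$ be the charge density, and let $E^T$ be the divergence-free part of $E$. We consider two ensembles.

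\smallskip\noindent
\textbf{Case (S).} The parameter $\gamma\ge0$ is fixed, and the initial law is proportional to $e^{-\HH}dA\,d\phi\,dE\,dv$.

\smallskip\noindent
\textbf{Case (G).} We take $\gamma=0$ and impose the Gauss law $\dv E=\rho-\int\rho$, with the usual neutralizing background on the torus. The initial law is proportional to $e^{-\HH}dA\,d\phi\,dE^T\,dv$.

\smallskip
In both cases the solution is global and stationary. Case (S) is a finite-dimensional kinetic Langevin equation. In Case (G), stationarity follows from Liouville's theorem and the conservation of $\HH$ and $\dv E-\rho$. We denote the fields by $A_N,E_N,B_N$. The increment $A_N(t)-A_N(0)$ means $\int_0^tE_N(t')dt'$ and is gauge invariant.

\begin{theorem}\label{THM}
The following statements hold in both cases.

\textup{(i)} For every real trigonometric polynomial vector field $\psi$, there is $C=C(\psi,\gamma,K_0)$ such that, for all large $N$ and all $t\ge0$,
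\begin{equation}\label{main}
\E\big[(A_N(t)-A_N(0),\psi)^2\big]\le C\,\frac{(1+t)^2}{\log N}.
\end{equation}

\textup{(ii)} For every $T>0$ and $s>1$,
\[
\lim_{N\to\infty}\E\sup_{0\le t\le T}\Big(\|A_N(t)-A_N(0)\|_{H^{-s}}^2+\|B_N(t)-B_N(0)\|_{H^{-s-1}}^2\Big)=0 .
\]

\textup{(iii)} Let $\psi_*=(\cos x_2,0)$ and $T>0$. No subsequence of $(E_N,\psi_*)$ converges in law in $L^1(0,T)$. In particular, no subsequence of $E_N$ converges in law in $C([0,T];\mathcal D'(\T^2))$.
\end{theorem}

Since $E_N$ and $B_N$ are gauge invariant, no change of gauge can restore convergence. For the usual Higgs potential, the power of $\log N$ in \eqref{main} cannot be improved.

\begin{proposition}\label{PROP:sharp}
Let $V_N(r)=cr^2+b_Nr$, where $c>0$ is fixed and $|b_N|\les\log N$. Then, in both cases,
\[
\sup_{0\le t\le1}\E\big[(A_N(t)-A_N(0),\psi_*)^2\big]\sim\frac1{\log N}.
\]
\end{proposition}

\subsection{From variance blowup to freezing}

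Our starting point is an observation of Oh and Okamoto \cite{OO}. They considered quadratic wave and heat equations on $\T^2$ forced by $\jb\nabla^\alpha\xi$. Two high frequencies can produce a low one, and the variance of this contribution diverges for $\alpha\ge\frac12$. The heat semigroup postpones the divergence to $\alpha=1$. The wave propagator does not, because the two waves can have nearly the same temporal frequency.

When $\phi$ is a Gaussian free field, the current $\im(\bar\phi\nabla\phi)$ has the homogeneity of $|\jb\nabla^{1/2}\phi|^2$. Thus \eqref{MKG} sits exactly at the wave threshold $\alpha=\frac12$ and strictly below the heat threshold. The variance of a low mode of the current is of order $\sum_{|p|\le N}\jb p^{-2}\sim\log N$. This is also the type of divergence found in \cite{BR}.

We use this divergence to obtain an estimate for the nonlinear solution. Let $\LL$ be the generator of \eqref{LMKG}. We construct an observable $G$ that isolates the non-oscillating high-to-low part of the current, and prove
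\begin{equation}\label{balance}
\LL G=-\sigma_N\,(E,\psi)+O(\sqrt{\sigma_N}),\qquad G=O(\sqrt{\sigma_N}),\qquad\sigma_N\sim\log N.
\end{equation}
The coefficient of $E$ is comparable to the variance of the current, whereas every other term has the size of its standard deviation. Integrating in time and dividing by $\sigma_N$ gives \eqref{main}. All estimates are made at a fixed time, so no solution theory is needed. The main difficulty is that the errors must be bounded without logarithmic losses, under a non-Gaussian measure.

\begin{remark}
The mechanism is known at a formal level in thermal field theory. B\"odeker, McLerran, and Smilga \cite{BMS} argued that real-time correlations of classical gauge fields are sensitive to the ultraviolet cutoff. Arnold, Son, and Yaffe \cite{ASY} predicted, in three dimensions, that the high modes slow down the magnetic field. See also \cite{LS} on the hybrid Monte Carlo algorithm. We are not aware of an earlier proof of such a statement for the nonlinear dynamics. Writing an observable as $\LL G$ plus a small error is a standard device in hydrodynamic limits \cite{KL}, and the corrector in Subsection \ref{SUB:a} is a normal form in the sense of Shatah \cite{Shatah}.
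\end{remark}

\begin{remark}
For several scalar equations with randomness rougher than that of the Gibbs measure, one obtains limits beyond variance blowup by sending an amplitude or a coupling constant to zero \cite{Hairer,LLOT,LLLOT}. See \cite{OT} for a related notion of probabilistic ill-posedness. In Theorem \ref{THM}, the charge and the temperature stay fixed.
\end{remark}

\begin{remark}
The convergence in Theorem \ref{THM}\,(ii) persists, in probability, for initial laws whose densities with respect to the Gibbs measure are uniformly integrable. For example, one may add a fixed smooth divergence-free field to $E_N(0)$. Our proof does use equilibrium, and it does not cover white noise forcing without damping, which is the setting of \cite{BR}. We make no claim about the limit of $\phi$ or about non-abelian groups.
\end{remark}

Section \ref{SEC:2} introduces the Coulomb gauge and the probabilistic tools. In Section \ref{SEC:3}, we define $G$, state the estimates behind \eqref{balance}, and deduce Theorem \ref{THM} and Proposition \ref{PROP:sharp}. The estimates are proved in Section \ref{SEC:4}.

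\section{Basic lemmas}\label{SEC:2}

\subsection{Notations}

Throughout, we set
\[
L=\log N,\qquad M=N^{1/2},
\]
and we usually drop the subscript $N$. Implicit constants may depend on $\psi,\gamma,K_0$.

Frequencies belong to $\Z^2/N\Z^2$. We write $|p|$ for the length of the shortest representative and $\jb p=(1+|p|^2)^{1/2}$. The functions $e_p=e^{ip\cdot x}$ are orthonormal. The operator $H_0=-\Delta$ has symbol $\lambda(p)=4\eps^{-2}\sum_j\sin^2(\eps p_j/2)$, and
\begin{equation}\label{lam}
\tfrac4{\pi^2}|p|^2\le\lambda(p)\le|p|^2,\qquad \partial_j\lambda(p)=2s_j(p),\qquad s_j(p):=\eps^{-1}\sin(\eps p_j).
\end{equation}
We put $\Gamma=(1+H_0)^{-1}$ and write $\Gamma(p)$ for its symbol. The operator $(-\Delta)^{-1}$ is extended by zero on constants.

The matrix of an operator $X$ in the basis $(e_p)$ is denoted by $X(p,q)$. We split $X=X^\flat+X^\sharp$, where
\[
X^\flat(p,q)=X(p,q)\,\ind_{|q|/4\le|p|\le4|q|}.
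\]
Both parts are Hermitian if $X$ is. We write $m_{pq}=\max(|p|,|q|)$ and $\{X,Y\}=XY+YX$.

\subsection{The Coulomb gauge}\label{SUB:Coulomb}

Let $\chi=-(-\Delta)^{-1}\dv A$. From now on, $(A,\phi,v)$ stands for $(A-\nabla\chi,e^{-i\chi}\phi,e^{-i\chi}v)$, so that $\dv A=0$. Write
\[
E=E^T-\nabla a,\qquad a=(-\Delta)^{-1}\dv E .
\]
In Case (G), we have $a=(-\Delta)^{-1}\rho$. Since $\partial_t\chi=-a$, the equations become
\begin{equation}\label{CMKG}
\begin{aligned}
dA&=E^Tdt,\qquad d\phi=(v+ia\phi)\,dt,\\
dv&=(-H_A\phi-2V'(|\phi|^2)\phi+iav-\gamma v)\,dt+\sqrt{2\gamma}\,d\beta'',\\
da&=\big((-\Delta)^{-1}\dv J-\gamma a\big)dt+\sqrt{2\gamma}\,(-\Delta)^{-1}\dv d\beta,
\end{aligned}
\end{equation}
where $\beta''$ is a standard Brownian motion independent of $\beta$. The proof of Theorem \ref{THM} does not use the equation for $E^T$, except through stationarity.

Let $\bar A=\int A$. Up to constant phases, $\mathcal Z_N$ acts on the new variables by
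\[
\tau_n(A,\phi,v)=(A+n,e_n\phi,e_nv),\qquad n\in\Z^2.
\]
The Gibbs expectation of a function invariant under the $\tau_n$ and under constant phases is therefore computed with the density $e^{-\HH}$ on $\{\bar A\in[0,1)^2\}$. We denote by $\mu$ the measure with the same normalized density on the larger set $\{|\bar A|\le2\}$. Its total mass is $O(1)$.

\begin{lemma}\label{LEM:W}
Let $\dv A=0$. Then $H_A=H_0+W+R$, where $\|R\|\les\|A\|_\infty^2$ and $W=W[A]$ is Hermitian, with
\[
W(p,q)=\ft A(p-q)\cdot w(p,q),\qquad w_j(p,q)=i\eps^{-1}(e^{i\eps q_j}-e^{-i\eps p_j}).
\]
In particular, $w(p,p)=-2s(p)$. Moreover,
\begin{equation}\label{null}
\|Wf\|\les\|A\|_\infty\|\nabla f\|,\qquad |W(p,q)|\les|\ft A(p-q)|\min(|p|,|q|).
\end{equation}
\end{lemma}

\begin{proof}
Expanding $e^{\pm i\eps A_j}$ to first order gives the bound on $R$ and
\begin{align*}
Wf(x)&=\frac i\eps\sum_j\big(A_j(x)f(x+\eps\mathbf e_j)-A_j(x-\eps\mathbf e_j)f(x-\eps\mathbf e_j)\big)\\
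&=i\sum_j\big(A_j(x)\nabla_jf(x)+A_j(x-\eps\mathbf e_j)\nabla_j^-f(x)\big)+i(\dv A)(x)f(x).
\end{align*}
The first line gives the matrix. The second gives the first bound in \eqref{null}, and the second bound with $|q|$. The bound with $|p|$ follows from $W=W^*$.
\end{proof}

\subsection{Comparison with a Gaussian measure}

Let $\nu$ be the probability measure under which the following are independent:
\begin{itemize}
\item $\bar A$, uniform on $\{|\bar A|\le2\}$;
\item $A-\bar A$, divergence free, with density proportional to $e^{-\frac12\|\curl A\|^2}$;
\item $\phi$, with density proportional to $e^{-\frac12(\phi,(1+H_0)\phi)}$, so that $\E_\nu|\ft\phi(p)|^2=2\Gamma(p)$;
\item the white noises $v$ and $E^T$ and, in Case (S), the longitudinal white noise $\nabla a$.
\end{itemize}
We call the fields in the last item the \emph{momenta}. We have $d\mu=Z^{-1}e^{-I}d\nu$, where
\[
I=\tfrac12\big(\phi,(H_A-H_0-1)\phi\big)+\int V(|\phi|^2)+U.
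\]
Here $U=0$ in Case (S), and $U=\frac12(\rho,(-\Delta)^{-1}\rho)$ in Case (G).

The \emph{normalized variables} are $\Gamma(p)^{-1/2}\ft\phi(p)$, the components of $\lambda(p)^{1/2}\ft A(p)$, the Fourier coefficients of the momenta, and the conjugates of all these. We denote any of them by $g_p$, assigning the frequency $-p$ to a conjugate. Under $\nu$, two such variables can be paired in Wick's theorem only if they come from the same field and have opposite frequencies. The \emph{kernel} of a polynomial is its array of coefficients in these variables. Kernels may depend on $\bar A$, and all bounds under $\nu$ are conditional on $\bar A$ and uniform in it.

We use two standard facts about polynomials $F$ of degree at most $n$ in Gaussian variables \cite[Chapters 3, 5, 6]{Janson}. First, $\|F\|_{L^2(\nu)}$ is at most $C_n$ times the sum of the $\ell^2$-norms of the kernel and of its contractions along all partial pairings. Second,
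\begin{equation}\label{tail}
\nu\big(|F|>t\|F\|_{L^2(\nu)}\big)\les\exp(-c_nt^{2/n}).
\end{equation}
Both facts also hold for polynomials with values in a Hilbert space.

We write $X\prec b$, or $X=O_\prec(b)$, if for every $r<\infty$ there is $C$ such that $\|X\|_{L^r(\mu)}\le L^Cb$ for large $N$. Such bounds can be multiplied.

\begin{lemma}\label{LEM:transfer}
Let $F_j$, $j\le N^{10}$, be Hilbert space valued polynomials of bounded degree in the normalized variables, with $\|F_j\|_{L^2(\nu)}\le b$. Then $\max_j|F_j|\prec b$. In particular,
\begin{equation}\label{sup}
\|A\|_\infty+\|a\|_\infty+\|\phi\|_\infty\prec1 .
\end{equation}
\end{lemma}

\begin{proof}
The covariance of $\phi$ at neighboring sites is real and $O(L)$. Hence
\[
\big|\E_\nu(\phi,(H_A-H_0)\phi)\big|\les L\,\eps^{-2}\sum_j\E_\nu\int(1-\cos\eps A_j)\les L^2.
\]
Also, $\E_\nu|\ft\rho(k)|^2\les L$ gives $\E_\nu U\les L^2$. By Jensen's inequality,
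\begin{equation}\label{Z}
-\log Z\les L^2+\E_\nu\int|V(|\phi|^2)|\le L^C.
\end{equation}

Put $\delta=L^{-K_0}$, and let $0\le\eta\le1$ satisfy $\eta(1+4\|A\|_\infty^2)\le\delta$. By \eqref{V} and $U\ge0$,
\[
(1+\eta)I+\tfrac12(\phi,(1+H_0)\phi)\ge\tfrac12(\phi,P\phi)-2L^{K_0},\qquad P=(1+\eta)H_A-\eta H_0+2\delta-\eta .
\]
We apply the diamagnetic argument of \cite{BFS} to $P$. In position space, $P=c-T$, where $c=4\eps^{-2}+2\delta-\eta$ and $T$ connects nearest neighbors. Since $|(1+\eta)e^{i\theta}-\eta|\le1+\eta\theta^2$, we have
\[
|T(x,y)|\le T_0(x,y):=(\eps^{-2}+\eta\|A\|_\infty^2)\ind_{x\sim y}.
\]
Moreover, $\|T_0\|<c$ and $c-T_0\ge H_0+\delta$. Expanding $\log\det(1-T/c)$ in traces of powers, we get $P>0$ and $\det P\ge\det(H_0+\delta)\ge e^{-CL}\det(H_0+1)$. Therefore
\begin{equation}\label{dens}
\E_\nu\big[(Z^{-1}e^{-I})^{1+\eta}\,\big|\,A\big]\le e^{L^C}.
\end{equation}

With $\eta=0$, the same computation gives $\mu\le e^{L^C}\nu'$. Here $\nu'$ is the probability measure obtained from $\nu$ by giving $\phi$ the conditional density proportional to $e^{-\frac12(\phi,(H_A+2\delta)\phi)}$. By Gaussian tail bounds under $\nu'$, each normalized variable has $L^r(\mu)$-norm $O_r(N^2)$, and $\mu(\|A\|_\infty>L^{C_1})\le e^{-L^2}$ for some $C_1$.

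On $\{\|A\|_\infty\le L^{C_1}\}$, we use \eqref{dens} with $\eta=L^{-C_2}$. H\"older's inequality gives, for every event $\Sigma$,
\[
\mu(\Sigma)\le e^{-L^2}+e^{L^C}\nu(\Sigma)^{\eta/(1+\eta)}.
\]
By \eqref{tail}, the event $\Sigma=\{\max_j|F_j|>L^{C_3}b\}$ thus has $\mu(\Sigma)\le2e^{-L^2}$ if $C_3$ is large. Finally, expanding in Hermite polynomials gives $\|F_j\|_{L^{2r}(\mu)}\les_rN^Cb$. The contribution of $\Sigma$ to the $L^r(\mu)$-norm is then $o(b)$ by Cauchy--Schwarz.
\end{proof}

\subsection{Estimates without logarithmic loss}

Lemma \ref{LEM:transfer} loses powers of $L$, which we cannot afford in the leading errors of \eqref{balance}. We avoid the loss by applying the lemma to the squared gradient, which is strongly concentrated. Let $\nabla_{\rm m}$ denote the gradient in the momenta.

\begin{lemma}\label{LEM:Poin}
Under $\mu$, conditionally on $(A,\phi)$, the momenta are centered Gaussian with covariance at most the identity, and so is $E$. The field $E^T$ is a divergence-free white noise, independent of $(A,\phi,v,a)$. If $F$ is an odd polynomial in the momenta, with coefficients depending on $(A,\phi)$, then
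\[
\|F\|_{L^2(\mu)}\le\|\nabla_{\rm m}F\|_{L^2(\mu)}.
\]
\end{lemma}

\begin{proof}
In Case (S), the conditional covariance is the identity. In Case (G), $\nabla a=\mathcal Rv$ for a real-linear map $\mathcal R$ depending on $\phi$. The covariances of $v$ and $\nabla a$ are then $(1+\mathcal R^*\mathcal R)^{-1}$ and $\mathcal R(1+\mathcal R^*\mathcal R)^{-1}\mathcal R^*$, both at most $1$. An odd polynomial has conditional mean zero, so the last claim is the Gaussian Poincar\'e inequality.
\end{proof}

We call a polynomial \emph{admissible} if it is a sum of boundedly many terms
\begin{equation}\label{adm}
\sum_{k_1+\dots+k_n=\ell}c(k_1,\dots,k_n):\!g_{k_1}\cdots g_{k_n}\!:\,,\qquad
|c|\les m^{1-n}\ind_{m\ges M},\quad m=\max_j|k_j|,
\end{equation}
where $n\in\{2,3\}$, $\ell$ is fixed, and the Wick product refers to $\nu$.

\begin{lemma}\label{LEM:adm}
If $F$ is admissible and odd in the momenta, then $\|F\|_{L^2(\mu)}\les L^{1/2}$.
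\end{lemma}

\begin{proof}
Let $\omega(k)=(M+|k|)^{-2}$, so that $\sum\omega\les L$ and $\sum\omega^2\les M^{-2}$. If one frequency in \eqref{adm} is fixed to be $k$, the sum of $|c|^2$ over the others is $O(\omega(k))$.

Take $n=3$. Then $|\nabla_{\rm m}F|^2$ is bounded by finitely many sums of the form
\[
S=\sum_k|Y_k|^2,\qquad Y_k=\sum_{k_2+k_3=\ell-k}c(k,k_2,k_3):\!g_{k_2}g_{k_3}\!:\,.
\]
We have $\E_\nu S\les\sum\omega\les L$. The component of $S$ of order four has kernel $c(k,k_2,k_3)\overline{c(k,k_2',k_3')}$, in which $k$ is determined by $(k_2,k_3)$. Its squared $\ell^2$-norm is $O(\sum\omega^2)$. In the component of order two, one factor of $Y_k$ is paired with one of $\overline{Y_k}$. The remaining factors have frequencies $k'$ and $-k'$, and their coefficient is $O(\omega(k'))$.

Hence $\|S-\E_\nu S\|_{L^2(\nu)}\les M^{-1}$, and Lemma \ref{LEM:transfer} gives $\int S\,d\mu\les L$. For $n=2$, we have $S\les\sum_k\omega(k)|g_k|^2$ and the same argument applies. We conclude by Lemma \ref{LEM:Poin}.
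\end{proof}

\section{Freezing of the electromagnetic field}\label{SEC:3}

\subsection{Reformulation as a balance law}

Fix $\psi$ as in Theorem \ref{THM}. Let $h:\R^2\to[0,1]$ be smooth and radial, supported in $\{M\le|p|\le N/20\}$, equal to $1$ on $\{2M\le|p|\le N/40\}$, and such that $|\nabla h|\les|p|^{-1}$. Put $\kappa(p)=h(p)p/|p|^2$ and define a Hermitian operator $K$ by
\[
K(p,q)=\ft\psi(p-q)\cdot\frac{\kappa(p)+\kappa(q)}2 .
\]
Then $\|K\|\les M^{-1}$ and $\Tr K^2\les L$. Since $\kappa$ is odd, $\Tr K=0$. By the symmetries of the square lattice,
\begin{equation}\label{sigma}
4\sum_p\kappa_i(p)s_j(p)\Gamma(p)=\sigma_N\delta_{ij},\qquad\text{where}\quad\sigma_N\sim\sum_p\frac{h(p)}{|p|^2}\sim L .
\end{equation}
This is the divergent sum of \cite{OO} at $\alpha=\frac12$.

With $W=W[A]$, we define
\[
P_0=\tfrac12\{K,H_0\},\qquad P_1=\tfrac12\{K,W\}^\flat,\qquad
G_0=(v,Kv)+(\phi,(P_0+P_1)\phi).
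\]
The second term of $G_0$ is a high-frequency version of $(J,\psi)$, and the first cancels its fast oscillations. Note that
\[
2(P_0+P_1-KH_A)=[H_0,K]+[W,K]^\flat-2(KW)^\sharp-2KR .
\]
The It\^o correction to $(v,Kv)$ is a multiple of $\Tr K=0$. Therefore \eqref{CMKG} gives
\begin{equation}\label{LG}
\LL G_0=T_1+T_2+T_3+T_4,
\end{equation}
where
\begin{align*}
T_1&=\tfrac12\big(\phi,\{K,W[E^T]\}^\flat\phi\big),\\
T_2&=\big(v,([H_0,K]+[W,K]^\flat-2(KW)^\sharp)\phi\big),\\
T_3&=-2\big(Kv,R\phi+2V'(|\phi|^2)\phi\big)-2\gamma(v,Kv),\\
T_4&=(v,i[K,a]v)+(\phi,i[P_0+P_1,a]\phi).
\end{align*}
The next three propositions are proved in Section \ref{SEC:4}.

\begin{proposition}\label{PROP:G}
We have $\|G_0\|_{L^2(\mu)}+\|\nabla_{\rm m}G_0\|_{L^2(\mu)}\les L^{1/2}$.
\end{proposition}

\begin{proposition}\label{PROP:T}
We have $\|T_1+T_2+T_3+\sigma_N(E^T,\psi)\|_{L^2(\mu)}\les L^{1/2}$.
\end{proposition}

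\begin{proposition}\label{PROP:a}
There is a polynomial $G_1$ in $(\phi,v,a)$, invariant under constant phases, such that $|G_1|+|\nabla_{\rm m}G_1|\prec M^{-1}$ and
\[
\|T_4+\LL G_1-\sigma_N(\nabla a,\psi)\|_{L^2(\mu)}\les L^{1/2}.
\]
In Case \textup{(G)}, one can take $G_1=0$.
\end{proposition}

Since $E=E^T-\nabla a$, the function $G=G_0+G_1$ satisfies \eqref{balance} in $L^2(\mu)$.

\subsection{Proof of Theorem \ref{THM}}

(i) The function $G$ is invariant under constant phases but not under the $\tau_n$. Choose $\theta\in C_c^\infty((-1,1)^2)$ with $\sum_{n\in\Z^2}\theta(\cdot+n)=1$, and set
\[
\widetilde G=\sum_{n\in\Z^2}\big(\theta(\bar A)G\big)\circ\tau_n .
\]
This is a smooth function on the phase space of \eqref{LMKG}. With $\bar E=\int E$, we have $\LL\widetilde G=-\sigma_N(E,\psi)+\mathfrak r$, where
\[
\mathfrak r=\sum_n\Big(\theta(\bar A)\big(\LL G+\sigma_N(E,\psi)\big)+G\,\bar E\cdot\nabla\theta(\bar A)\Big)\circ\tau_n .
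\]
At most four terms of these sums are nonzero at any point, and $\bar E$ is a standard Gaussian vector independent of $G$. By Propositions \ref{PROP:G}--\ref{PROP:a}, the functions $\widetilde G$, $\nabla_{\rm m}\widetilde G$, and $\mathfrak r$ have $L^2$-norm $O(L^{1/2})$ under the Gibbs measure.

It\^o's formula gives
\[
\sigma_N\int_0^t(E(t'),\psi)\,dt'=\widetilde G(0)-\widetilde G(t)+\int_0^t\mathfrak r(t')\,dt'+\mathcal M(t),
\]
where $\mathcal M$ is a martingale with quadratic variation $2\gamma\int_0^t|\nabla_{\rm m}\widetilde G|^2dt'$. By stationarity, the right-hand side has $L^2$-norm $O((1+t)L^{1/2})$. Since $\sigma_N\sim L$, this proves \eqref{main}.

\smallskip
(ii) Let $I_k(t)=\int_0^t\ft E(t',k)dt'$. Lemma \ref{LEM:Poin} gives $\E|\ft E(t,k)|^2\les1$, so $\E\sup_{t\le T}|I_k|^2\les T^2$ uniformly in $k$ and $N$. For fixed $k$, part (i) gives
\[
\E\sup_{t\le T}|I_k(t)|^2\le2\int_0^T\E\big[|I_k(t)|\,|\ft E(t,k)|\big]dt\longrightarrow0 .
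\]
Since $\sum_k\jb k^{-2s}<\infty$ and $|\ft B(t,k)-\ft B(0,k)|\les|k||I_k(t)|$, the claim follows by dominated convergence.

\smallskip
(iii) The field $\psi_*$ is divergence free on the lattice. Hence $X_N(t)=(E_N(t),\psi_*)$ is a centered Gaussian of variance $\frac12$ for every $t$. Suppose that a subsequence converges in law in $L^1(0,T)$ to $X$. By (i), the primitive of $X$ vanishes almost surely, so $X=0$. Thus $\|X_N\|_{L^1(0,T)}\to0$ in probability along the subsequence. These variables are bounded in $L^2$, so their means tend to zero. But each mean equals $T/\sqrt\pi$, a contradiction. \qed

\subsection{Proof of Proposition \ref{PROP:sharp}}

For this potential, \eqref{Z} gives $Z\ge e^{-CL^2}$. We also have $V(r)-\frac c2r^2\ge\frac r2-CL^2$, and $\det(H_A+1)\ge\det(H_0+1)$ by the diamagnetic argument above. It follows that
\[
\E\exp\Big(\frac c2\int|\phi|^4\Big)\le e^{CL^2}.
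\]
Jensen's inequality then gives $\E\|\phi\|^2\les L$.

Return to the variables of \eqref{LMKG}, and let $\partial$ be the derivative in $A$ in the direction $\psi_*$. The drift of $(E,\psi_*)$ is $-\partial\HH-\gamma(E,\psi_*)$. The Gauss law does not involve $A$, so in both cases we may integrate by parts:
\[
\E(\partial\HH)^2=\E\,\partial^2\HH\les1+\E\|\phi\|^2\les L .
\]
By stationarity, $\|(E(t)-E(0),\psi_*)\|_{L^2}\les tL^{1/2}+t^{1/2}$. Consequently,
\[
\big\|(A(t)-A(0),\psi_*)\big\|_{L^2}\ge t\big(2^{-1/2}-CtL^{1/2}-Ct^{1/2}\big).
\]
Taking $t=c_0L^{-1/2}$ with $c_0$ small gives the lower bound. The upper bound is \eqref{main}. \qed

\section{On the stochastic terms in the balance law}\label{SEC:4}

In this section, $\ell$ ranges over the finite Fourier support of $\psi$, and
\[
k=p-q-\ell .
\]
The entries of $K$ and $P_0$ vanish unless $p-q$ is one of the $\ell$'s and $|q|\ges M$. They satisfy
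\begin{equation}\label{symb}
\begin{aligned}
|K(q+\ell,q)|&\les(M+|q|)^{-1},& |\nabla_qK(q+\ell,q)|&\les(M+|q|)^{-2},\\
|P_0(q+\ell,q)|&\les|q|,& |\nabla_qP_0(q+\ell,q)|&\les1 .
\end{aligned}
\end{equation}
Every matrix below that is built from $K$ vanishes unless $m_{pq}\ges M$. On its $\sharp$ part, we have $\jb k\sim m_{pq}$. On its $\flat$ part, we have $|p|\sim|q|$, and the support of $h$ ensures that no reduction modulo $N$ occurs in $k$.

\subsection{Proof of Proposition \ref{PROP:G}}

Since $\nabla_{\rm m}G_0=2Kv$, the gradient bound follows from Lemma \ref{LEM:Poin} and $\Tr K^2\les L$.

The function $G_0$ is even in the momenta, so we bound it by integration by parts. Let $X$ be the vector field $(K\phi,Kv)$ in the variables $(\phi,v)$. It is divergence free because $\Tr K=0$. Hence
\begin{equation}\label{IBP}
\int(X\HH)^2d\mu=\int X^2\HH\,d\mu .
\end{equation}
We first check that $G_0-X\HH\prec M^{-1}$. We have
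\[
X\HH-G_0=\big(\phi,(KW)^\sharp\phi\big)+\big(K\phi,R\phi+2V'(|\phi|^2)\phi\big)+XU .
\]
By \eqref{null} and \eqref{symb},
\begin{equation}\label{KW}
|(KW)(p,q)|\les\sum_\ell|\ft A(k)|\,\frac{\min(\jb p,\jb q)}{\jb p}.
\end{equation}
So the first term has kernel $O(m_{pq}^{-2}\jb p^{-1})$, whose $\ell^2$-norm is $O(L^{1/2}M^{-1})$. It has no contraction, since a $\sharp$ part has zero diagonal. It is therefore $O_\prec(M^{-1})$ by Lemma \ref{LEM:transfer}. The second term is $O_\prec(M^{-1})$ by \eqref{sup} and $\|K\|\les M^{-1}$. For $j=0,1,2$, the Fourier coefficients of $X^j\rho$ have $\nu$-variance $O(LM^{-2j})$. Thus $\|(-\Delta)^{-1/2}X^j\rho\|\prec M^{-j}$, which gives $|XU|+|X^2U|\prec M^{-1}$.

Next,
\[
X^2\HH=2\|Kv\|^2+(K\phi,H_AK\phi)+(H_AK^2\phi,\phi)+X^2\!\int V(|\phi|^2)+X^2U .
\]
The contributions of $W$, $R$, $V$, and $U$ are $O_\prec(M^{-1})$. For $W$, this uses \eqref{null} and $\|\nabla Kf\|\les\|f\|$. What remains is a quadratic form whose kernel is supported within a bounded distance of the diagonal and is $O((M+|p|)^{-2})$. Under $\nu$, it has mean $O(L)$ and variance $O(M^{-2})$. Lemma \ref{LEM:transfer} gives $\int X^2\HH\,d\mu\les L$, and \eqref{IBP} completes the proof. \qed

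\subsection{Proof of Proposition \ref{PROP:T}}

\noindent$\bullet$ \textbf{The term $T_1$.}
The entries of $\{K,W[E^T]\}^\flat$ are sums of coefficients $\ft{E^T}(k)$ multiplied by bounded factors. The kernel of $T_1$ is therefore $O(m_{pq}^{-2})$, and its Wick-ordered part is admissible and odd in the momenta. The only contraction pairs the two copies of $\phi$. By \eqref{symb} and Lemma \ref{LEM:W},
\[
\{K,W[E^T]\}(p,p)=\sum_\ell\Big(-4\big(\ft\psi(\ell)\cdot\kappa(p)\big)\big(\ft{E^T}(-\ell)\cdot s(p)\big)+O\big(|p|^{-1}|\ft{E^T}(\ell)|\big)\Big).
\]
Hence, by \eqref{sigma}, the contraction equals
\[
\sum_p\Gamma(p)\{K,W[E^T]\}(p,p)=-\sigma_N(E^T,\psi)+O_\prec(M^{-1}).
\]
Lemma \ref{LEM:adm} now gives $\|T_1+\sigma_N(E^T,\psi)\|_{L^2(\mu)}\les L^{1/2}$.

\smallskip
\noindent$\bullet$ \textbf{The term $T_2$.}
The fields $v,A,\phi$ are independent under $\nu$, so there is no contraction. The entries of $[H_0,K]$ are bounded, so $(v,[H_0,K]\phi)$ is admissible with $n=2$. Next,
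\[
[W,K](p,q)=\sum_\ell\ft A(k)\cdot\big(w(p,q+\ell)K(q+\ell,q)-K(p,p-\ell)w(p-\ell,q)\big).
\]
On the $\flat$ part, the two values of $w$ are $O(|p|)$ and differ by $O(1)$. The two values of $K$ are $O(|p|^{-1})$ and differ by $O(|k||p|^{-2})$. The expression in parentheses is thus $O(\jb k/|p|)$, and the kernel of $(v,[W,K]^\flat\phi)$ is $O(m_{pq}^{-2})$. The terms with $k=0$, which contain $\bar A$, are admissible with $n=2$. By \eqref{KW}, the kernel of $(v,(KW)^\sharp\phi)$ is at most a constant times
\[
\frac{\min(\jb p,\jb q)}{m_{pq}\jb p\jb q}\les m_{pq}^{-2}.
\]
So $T_2$ is admissible. It is linear in $v$, and Lemma \ref{LEM:adm} applies.

\smallskip
\noindent$\bullet$ \textbf{The term $T_3$.}
By Lemma \ref{LEM:Poin} and \eqref{sup}, its first part has conditional second moment at most
\[
4\big\|K\big(R\phi+2V'(|\phi|^2)\phi\big)\big\|^2\prec M^{-2}.
\]
Its second part occurs only in Case (S), where $v$ is a white noise. That part has mean zero and variance $O(\Tr K^2)=O(L)$. \qed

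\subsection{Proof of Proposition \ref{PROP:a}}\label{SUB:a}

Put $Z_v=i[K,a]$ and $Z_\phi=i[P_0,a]$, so that
\[
T_4=(v,Z_vv)+(\phi,Z_\phi\phi)+(\phi,i[P_1,a]\phi).
\]

We begin with the last term. It equals $\sum_{n\ne0}\ft a(n)Y_n$, where $Y_n=\int\bar\phi\,i[P_1,e_n]\phi$. Recall that $|P_1(p,q)|\les\sum_\ell|\ft A(k)|$ and that $|p|\sim|q|\ges M$ on its support. The kernel of $Y_n$ thus has squared norm at most
\[
C\sum_{\pm}\sum_{|p|\ges M}\sum_q\frac1{\jb{p-q}^2|p|^2\jb{q\pm n}^2}\les\frac{L^2}{M^2}.
\]
Its contraction is $2i\Tr(e_n[\Gamma,P_1])$. This is bounded by
\[
C\sum_\ell|\ft A(n+\ell)|\sum_{|q|\ges M}\frac{|n|}{|q|^3},
\]
which has $L^2(\nu)$-norm $O(M^{-1})$. Hence $\max_n|Y_n|\prec M^{-1}$. By Lemma \ref{LEM:Poin}, the conditional second moment of $\sum\ft a(n)Y_n$ is $O(\sum|Y_n|^2/\lambda(n))$ in both cases, since $\nabla a$ is the longitudinal part of $-E$. The last term of $T_4$ is therefore $O_\prec(M^{-1})$.

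For the other two terms, write $Z_v(p,q)=\sum_\ell\ft a(k)z_v^\ell(p,q)$, and likewise for $Z_\phi$. Here $z_v^\ell(p,q)=i(K(p,p-\ell)-K(q+\ell,q))$, and $z_\phi^\ell$ is the same with $P_0$ in place of $K$. By \eqref{symb},
\begin{equation}\label{z}
|z_v^\ell(p,q)|\les\min\Big(\frac{\jb k}{\jb p\jb q},\ \frac1{M+|p|}+\frac1{M+|q|}\Big),\qquad|z_\phi^\ell(p,q)|\les\jb k .
\end{equation}
We have $\Tr Z_v=0$. Moreover, \eqref{lam} gives
\[
[\Gamma,P_0](q+\ell,q)=-2\big(\ell\cdot s(q)\big)\big(\ft\psi(\ell)\cdot\kappa(q)\big)\Gamma(q)+O(|q|^{-3}).
\]
By \eqref{sigma}, we obtain
\begin{align*}
2\Tr(Z_\phi\Gamma)=2i\Tr(a[\Gamma,P_0])
&=-\sigma_N\sum_\ell i\ell\cdot\ft\psi(\ell)\,\ft a(-\ell)+O_\prec(M^{-1})\\
&=\sigma_N(\nabla a,\psi)+O_\prec(M^{-1}).
\end{align*}
It remains to study
\[
F=(v,Z_vv)+(\phi,Z_\phi\phi)-2\Tr(Z_\phi\Gamma),
\]
in which both quadratic forms are Wick ordered for fixed $a$.

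\smallskip
\noindent$\bullet$ \textbf{Case (G).}
Here $\ft a(k)=\ft\rho(k)/\lambda(k)$, so $F$ is a quartic polynomial in $(\phi,v)$. The kernel of $\ft\rho(k)$ has squared norm $O(L)$. By \eqref{z}, the kernel of $F$ has squared norm at most
\[
C\sum_\ell\sum_{k\ne0}\frac L{|k|^4}\sum_q\frac{|k|^2\,\ind_{m_{pq}\ges M}}{\jb p^2\jb q^2}\les\frac{L^3}{M^2}.
\]
There is no full contraction, because $F$ is odd in $v$. A single contraction pairs a factor of $\rho$ with a factor of one of the quadratic forms. It leaves a bilinear form in $(\phi,v)$ whose two frequencies agree up to a sign and $O(1)$; call this frequency $p$. If two copies of $v$ are paired, the bound $|z_v^\ell|\les M^{-1}$ shows that the kernel is $O(LM^{-1}\jb p^{-1})$. If two copies of $\phi$ are paired, the kernel is at most
\[
\frac C{\jb p}\sum_q\frac{\ind_{m_{pq}\ges M}}{\jb q^2\jb{p-q}}\les\frac L{M\jb p},
\]
since $|q|\ges M$ or $|p-q|\ges M$ in this sum. Hence $\|F\|_{L^2(\nu)}\les L^{3/2}M^{-1}$, and $F\prec M^{-1}$. This proves the proposition with $G_1=0$.

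\smallskip
\noindent$\bullet$ \textbf{Case (S).}
Now $\nabla a$ is one of the momenta, and $F$ is cubic and odd in the momenta. Split $F=F^\flat+F^\sharp$ according to the splitting of $Z_v$ and $Z_\phi$, with the trace term included in $F^\flat$. By \eqref{z}, the kernel of $F$ is $O(\jb p^{-1}\jb q^{-1})$. Thus $F^\flat$ is admissible, and $\|F^\flat\|_{L^2(\mu)}\les L^{1/2}$.

The term $F^\sharp$ can be as large as the main term, but it oscillates in time. We remove it by setting
\[
G_1=(v,Q\phi),\qquad Q(p,q)=2\,\frac{Z_\phi^\sharp(p,q)+\lambda(q)Z_v^\sharp(p,q)}{\lambda(p)-\lambda(q)},
\]
with $Q^\flat=0$. Then $Q+Q^*=-2Z_v^\sharp$ and $H_0Q+Q^*H_0=2Z_\phi^\sharp$, so
\[
(v,Qv)-(H_0\phi,Q\phi)=-F^\sharp .
\]
The operator $Q=Q[a]$ is linear in $a$. By \eqref{lam}, $|\lambda(p)-\lambda(q)|\sim m_{pq}^2$ on its support. From \eqref{z}, we get
\begin{equation}\label{Q}
Q(p,q)=\sum_\ell\ft a(k)\,\mathfrak q^\ell(p,q),\qquad|\mathfrak q^\ell(p,q)|\les\frac{\ind_{|k|\sim m_{pq}\ges M}}{M+|p|}.
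\end{equation}
In particular,
\begin{equation}\label{Qphi}
\E_\nu\|Q\phi\|^2\les\sum_\ell\sum_{p,q}\frac{\ind_{|k|\ges M}}{(M+|p|)^2|k|^2\jb q^2}\les\frac{L^2}{M^2}.
\end{equation}
The same sum bounds the squared norm of the kernel of $G_1$. Lemma \ref{LEM:transfer} gives
\[
\|Q\phi\|+|G_1|+|\nabla_{\rm m}G_1|\prec M^{-1}.
\]

There is no It\^o correction to $G_1$, because it is linear in each of $v$ and $a$, whose noises are independent. With $b=(-\Delta)^{-1}\dv J$, equation \eqref{CMKG} gives
\begin{align*}
\LL G_1+F^\sharp={}&-\big(R\phi+2V'(|\phi|^2)\phi,Q\phi\big)+(iav,Q\phi)-2\gamma G_1\\
&-(W\phi,Q\phi)+\big(v,Q(ia\phi)\big)+\big(v,Q[b]\phi\big).
\end{align*}
Under $\mu$, the field $v$ is a white noise independent of $(A,\phi,a)$. Together with \eqref{sup}, this shows that the first line on the right-hand side is $O_\prec(M^{-1})$. For the second line, it suffices to prove
\begin{equation}\label{last}
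|(W\phi,Q\phi)|+\|Q(a\phi)\|+\|Q[b]\phi\|\prec M^{-1}.
\end{equation}

Write $b=b_0+b_1$, where $b_0=(-\Delta)^{-1}\im(\bar\phi\Delta\phi)$ is the value of $b$ at $A=0$. The current differs from its value at $A=0$ by $O(\|A\|_\infty\|\phi\|_\infty^2)$. So the part of $b_1$ at frequencies $\ges M$ has $L^2$-norm $O_\prec(M^{-1})$. By \eqref{Q} and Cauchy--Schwarz in $q$, we get $\|Q[b_1]\phi\|\prec M^{-1}$. For $k\ne0$,
\begin{equation}\label{b0}
\ft b_0(k)=\sum_n\mathfrak b(k,n)\,\overline{\ft\phi(n)}\,\ft\phi(n+k),\qquad|\mathfrak b(k,n)|=\frac{|\lambda(n+k)-\lambda(n)|}{2\lambda(k)}\les\frac{\jb n+\jb{n+k}}{|k|}.
\end{equation}

We are left with the three polynomials $(W\phi,Q\phi)$, $Q(a\phi)$, and $Q[b_0]\phi$. By \eqref{null} and \eqref{b0}, the kernels of $\ft{W\phi}(p)$, $\ft{a\phi}(q)$, and $\ft b_0(k)$ have squared norms $O(L)$, $O(L\jb q^{-2})$, and $O(L|k|^{-2})$. Comparing with the sum in \eqref{Qphi}, the kernel of each of the three polynomials has squared norm $O(L^3M^{-2})$. Each has one type of contraction.
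\begin{itemize}
\item In $(W\phi,Q\phi)$, the two copies of $\phi$ are paired. This leaves a bilinear form in $A$ and $a$ at frequency $|k|\ges M$, with kernel at most
\[
\frac C{|k|^2}\sum_q\frac1{\jb q(M+|q+k|)}\les\frac L{|k|^2}.
\]
Its $\ell^2$-norm is $O(LM^{-1})$.
\item In $Q(a\phi)$, the two copies of $a$ are paired. By \eqref{Q}, the $p$th Fourier coefficient of the result is $O(LM^{-1}\sum_\ell|\ft\phi(p-\ell)|)$.
\item In $Q[b_0]\phi$, the pairing forces $n=q$ in \eqref{b0}. Since $|q|\les|k|$ on the support of $Q$, we have $|\mathfrak b(k,q)|\les1$. Summing $\Gamma(q)$ over $q$ gives the same bound as in the previous item.
\end{itemize}
All three polynomials therefore have $L^2(\nu)$-norm $O(L^{3/2}M^{-1})$. Lemma \ref{LEM:transfer} gives \eqref{last}, which completes the proof. \qed

\end{document}
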